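\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\F{\mathcal F}
\def\Id{\mathrm{Id}}
\def\e{\varepsilon}
\def\ld{\underline{d}_\mu}
\def\ud{\overline{d}_\mu}
\def\dist{\operatorname{dist}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\begin{document}

\title[Dimensions of invariant measures for circle diffeomorphisms]
{The possible dimensions of invariant measures for circle diffeomorphisms of given rotation number and smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every irrational $\tau$ and every $2<r\le\infty$ we determine how small the Hausdorff and packing dimensions of the invariant measure of a $C^r$ circle diffeomorphism with rotation number $\tau$ can be. Both infima are given by one explicit recursion in the continued fraction denominators of $\tau$, and all larger values up to $1$ occur. This yields the optimal H\"older exponent of the conjugacy below the threshold for smooth linearization. It also characterizes the rotation numbers for which a $C^\infty$ diffeomorphism can have an invariant measure of upper pointwise dimension less than $1$. For $r<2$ every Hausdorff dimension occurs for every irrational $\tau$.
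\end{abstract}

\maketitle

\section{Introduction}

A basic problem in the dimension theory of dynamical systems is to find the dimension of an invariant measure from dynamical data \cite{ER,Yg}. For hyperbolic measures the relevant data are entropies and Lyapunov exponents. For a circle diffeomorphism without periodic points these vanish, and what remains is the rotation number and the smoothness of the map. In this paper we determine what these two pieces of information say about dimension.

The {\em lower and upper pointwise dimensions} of a measure $\mu$ at $x$ are
$$
 \ld(x)=\liminf_{\rho\to0}\frac{\log\mu(B(x,\rho))}{\log\rho},\qquad
 \ud(x)=\limsup_{\rho\to0}\frac{\log\mu(B(x,\rho))}{\log\rho}.
$$
Barreira, Pesin, and Schmeling \cite{BPS} proved that they agree almost everywhere for hyperbolic measures of $C^{1+\alpha}$ diffeomorphisms. Kalinin and Sadovskaya \cite{KS} showed that they can differ for circle diffeomorphisms.

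Let $\tau$ be irrational, and let $\F^r_\tau$ be the set of orientation-preserving $C^r$ circle diffeomorphisms with rotation number $\tau$. Non-integer $r$ refers to H\"older classes. Each $f\in\F^r_\tau$ has a unique invariant probability measure $\mu$. The functions $\ld$ and $\ud$ are constant $\mu$-almost everywhere, and their values are the Hausdorff dimension $\dim_H\mu$ and the packing dimension $\dim_P\mu$. For $r\ge2$ the distribution function $h$ of $\mu$ conjugates $f$ to the rotation $R_\tau$. We denote by $p_n/q_n$ the convergents of $\tau$, and put
$$
 Q_n=\log q_n,\qquad \omega=1+\limsup_{n\to\infty}Q_{n+1}/Q_n .
$$
Thus $\omega\in[2,\infty]$ is the irrationality exponent of $\tau$. It is finite for Diophantine numbers and infinite for Liouville numbers.

Two cases have been understood. If $r>\omega$, then $h$ is a $C^1$ diffeomorphism and both dimensions equal $1$. This is the theorem of Herman \cite{H} and Yoccoz \cite{Y}, in the sharp form due to Katznelson and Ornstein \cite{KO}; see also \cite{KT}. If $\tau$ is Liouville, then by a theorem of Sadovskaya \cite{S} every number in $[0,1]$ equals $\dim_H\mu$ for some $f\in\F^\infty_\tau$, and by Matsumoto \cite{M} the generic value is $0$. The examples in \cite{S} have $\dim_P\mu=1$, and it is asked there whether $\dim_P\mu<1$ is possible. These results leave open the Hausdorff dimension for $r\le\omega<\infty$, and the packing dimension for all $r\le\omega$.

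It turns out that the answers do not depend on $r$ and $\omega$ alone. They are given by the following recursion.

\begin{definition}\label{def}
For $2<r<\infty$ and $k\ge3$ define sequences $(L_n)_{n\ge k}$ and $(D_n)_{n\ge k}$ by
\begin{equation}\label{L}
 L_k=1,\quad L_{n+1}=\min\{L_n+Q_{n+1}-Q_n,\ (r-1)L_n\},\quad D_n=Q_n-L_n .
\end{equation}
Set
$$
 \beta_r(\tau)=\inf_k\,\liminf_{n\to\infty}\frac{Q_n}{Q_n+D_{n+1}},\qquad
 \gamma_r(\tau)=\inf_k\,\limsup_{n\to\infty}\frac{Q_n}{Q_n+D_{n}} .
$$
These numbers are nondecreasing in $r$. Their limits as $r\to\infty$ are denoted by $\beta_\infty(\tau)$ and $\gamma_\infty(\tau)$.
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
Let $\tau$ be any irrational number and let $2<r\le\infty$.
\begin{enumerate}
\item For every $f\in\F^r_\tau$ and every point $x$,
$$\ld(x)\ge\beta_r(\tau)\quad\text{and}\quad \ud(x)\ge\gamma_r(\tau).$$
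Moreover, $h$ is H\"older continuous with every exponent less than $\beta_r(\tau)$.
\item Every number in $(\beta_r(\tau),1]$ equals $\dim_H\mu$ for some $f\in\F^r_\tau$, and every number in $(\gamma_r(\tau),1]$ equals $\dim_P\mu$ for some $f\in\F^r_\tau$.
\item For $r=\infty$, and for all but countably many finite $r$, there is $f\in\F^r_\tau$ with both $\dim_H\mu=\beta_r(\tau)$ and $\dim_P\mu=\gamma_r(\tau)$.
\end{enumerate}
In particular, $\,\inf_{\F^r_\tau}\dim_H\mu=\beta_r(\tau)$ and $\,\inf_{\F^r_\tau}\dim_P\mu=\gamma_r(\tau)$.
\end{theorem}

A H\"older exponent of $h$ is a lower bound for $\dim_H\mu$. Hence $\beta_r(\tau)$ is also the supremum of the H\"older exponents that can be guaranteed for the conjugacy, and the theorem continues the linearization theory below its threshold $r=\omega$. The dimension starts to drop exactly at this threshold. It may drop continuously in $r$, or it may jump from $1$ to $1/\omega$.

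\begin{corollary}\label{corH}
Let $2<r<\infty$. If $r>\omega$, then $\beta_r(\tau)=1$. If $r\le\omega$, then
$$
 \frac1\omega\;\le\;\beta_r(\tau)\;\le\;\frac1{1+\omega-r}.
$$
For every $\omega\in(r,\infty)$ there is $\tau$ with this exponent for which the upper bound is attained. If $r<\omega$ and $Q_{n+1}/Q_n$ has a limit, then $\beta_r(\tau)=1/\omega$ and $\gamma_r(\tau)=1/2$.
\end{corollary}

The theorem also answers the question from \cite{S}, separately for each rotation number. The answer is not the same for all Liouville numbers.

\begin{corollary}\label{corP}
The set of values of $\dim_P\mu$ on $\F^\infty_\tau$ is $[\gamma_\infty(\tau),1]$, and $\gamma_\infty(\tau)\ge1/2$. For $\tau=\sum_{i\ge1}10^{-i!}$ this set is $[1/2,1]$. For a residual set of $\tau$ it is $\{1\}$.
\end{corollary}

There is a second transition at $r=2$. Below it, the arithmetic of $\tau$ puts no restriction on the Hausdorff dimension.

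\begin{theorem}\label{low}
Let $\tau$ be irrational.
\begin{enumerate}
\item If $f\in\F^2_\tau$, then $\ld(x)\ge1/\omega$ and $\ud(x)\ge1/2$ for all $x$. For Lebesgue almost every $\tau$, all $f\in\F^2_\tau$ have $\dim_H\mu=1$.
\item For every $\beta\in[0,1]$ there is a minimal diffeomorphism which belongs to $\F^r_\tau$ for all $r<2$ and has $\dim_H\mu=\beta$.
\end{enumerate}
\end{theorem}

Part (1) should be compared with the theorem of Hawkins and Schmidt \cite{HS}, by which $\F^2_\tau$ contains maps with singular $\mu$ for almost every $\tau$. We do not obtain exact formulas for $r=2$, and we do not study the packing dimension for $r<2$.

The recursion \eqref{L} has a geometric meaning. Among the arcs of $\mu$-measure about $1/q_n$, the longest can have length about $e^{-L_n}$ and the shortest about $e^{-D_n}/q_n$. Long arcs allow the next return map to be more nonlinear. If the next partial quotient is large enough, this nonlinearity brings the return map close to a saddle-node. The measure then concentrates in the bottleneck, while new long arcs appear outside it.

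The lower bounds follow the strategy of Yoccoz \cite{Y}, who compared consecutive return maps with an error of order $M^{(r-1)/2}$, where $M$ is the length of the longest arc. We need the exact exponent $r-2$, which corresponds to the threshold in \cite{KO,KT}. We also need a lower bound that remains valid when the error exceeds the main term. Both are proved in Proposition \ref{key}.

The examples use the conjugation method of Anosov and Katok \cite{AK}. In \cite{FS,S} its convergence comes from the Liouville property, which allows one to lose any fixed power of $q_n$ at each step. Here no power of $q_n$ may be lost. The new ingredient is Lemma \ref{step}, in which each perturbation is moved along orbits onto the long arcs, where its $C^r$ norm is smallest.

\section{Preliminaries}

\subsection{Closest returns}
(See \cite{H,Y} and the survey \cite{EFK}.) We identify maps of $S^1=\R/\Z$ with their lifts. Put
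$$
 \alpha_n=|q_n\tau-p_n|,\qquad \theta_n=\alpha_n/\alpha_{n-1},\qquad \nu_n=Q_{n+1}-Q_n .
$$
Then $1/(2q_n)<\alpha_{n-1}<1/q_n$, and $(\theta_n)$ is the orbit of $\tau \bmod 1$ under the Gauss map. Since $q_{n+2}\ge2q_n$,
\begin{equation}\label{growth}
 \nu_n+\nu_{n+1}\ge\log2,\qquad n-m\le1+3(Q_n-Q_m)\quad\text{for } n\ge m .
\end{equation}
In \eqref{L} we therefore have $L_n\to\infty$. Also $L_n\le Q_n$, and $D_n$ is nondecreasing.

Let $f\in\F^2_\tau$. Denote by $I_n(x)$ the interval between $x$ and $f^{q_n}(x)-p_n$, by $m_n(x)$ its length, and put $M_n=\max_x m_n(x)$. By Denjoy's theorem $h$ is a homeomorphism. Hence the intervals $I_n(x)$ are exactly the intervals of $\mu$-measure $\alpha_n$, and $M_n\to0$. The arcs $f^j(I_{n-1}(x))$, $0\le j<q_n$, have disjoint interiors. We use two further classical facts.

\begin{theorem}\label{classical}
Let $f\in\F^2_\tau$.
\begin{enumerate}
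\item {\rm(Herman \cite{H}; see also \cite{NT}.)} $(f^{q_n})'\to1$ uniformly.
\item {\rm(Yoccoz \cite{Y}.)} If $f$ is $C^3$, there is $C$ such that for all $n$, $x$, and $0\le j\le q_n$,
$$|(f^j)''(x)|/(f^j)'(x)\le C M_{n-1}^{1/2}/m_{n-1}(x).$$
\end{enumerate}
\end{theorem}

\subsection{Hausdorff and packing dimensions of measures}
(See \cite[Chapter 10]{F}.) The dimensions $\dim_H\mu$ and $\dim_P\mu$ are the infima of the corresponding dimensions of Borel sets of full measure. They equal the essential suprema of $\ld$ and $\ud$. For an ergodic measure of a diffeomorphism these two functions are invariant, and so are constant almost everywhere.

Lower bounds for them will come from upper bounds for
$$
 \delta_n=\max_x\,\bigl|\log\bigl(m_{n-1}(x)/\alpha_{n-1}\bigr)\bigr| .
$$
An interval $J$ with $\mu(J)\ge\alpha_n$ contains at least $\mu(J)/(2\alpha_n)$ non-overlapping intervals $I_n(y)$, so $|J|\ge\mu(J)e^{-\delta_{n+1}}/2$. An interval with $\mu(J)=\alpha_{n-1}$ has $|J|\ge\mu(J)e^{-\delta_n}$. Since $\alpha_{n-1}<1/q_n$, we get
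\begin{equation}\label{intervals}
\begin{aligned}
 \frac{\log|J|}{\log\mu(J)}&\le1+\frac{\delta_{n+1}+1}{Q_n}
   &&\text{if }\ \alpha_n\le\mu(J)<\alpha_{n-1},\\
 \frac{\log|J|}{\log\mu(J)}&\le1+\frac{\delta_n}{Q_n}
   &&\text{if }\ \mu(J)=\alpha_{n-1}.
\end{aligned}
\end{equation}

\section{Proofs}

\subsection{Proof of Theorem \ref{main}(1)}
Let $2\le r<\infty$ and $f\in\F^r_\tau$. For $r>2$ put $\eta_n=M_{n-1}^{r-2}$. For $r=2$ put
$$\eta_n=M_{n-1}+\max\{|f''(x)-f''(y)|:\ |x-y|\le M_{n-1}\}.$$
In both cases $\eta_n\to0$.

\begin{proposition}\label{key}
For each $\e\in(0,1)$ there is $C_\e\ge1$ such that for all large $n$ and all $x$,
$$
 \left|\log\frac{m_n(x)}{\theta_n\,m_{n-1}(x)}\right|\;\le\;
 s_n\overset{\rm def}{=}\max\{\,\e,\ \log(C_\e\eta_n/\theta_n)\,\}.
$$
\end{proposition}

\begin{proof}
Write $q=q_n$, $M=M_{n-1}$, $\eta=\eta_n$, $\theta=\theta_n$, and $\ell=m_{n-1}(x)$. Constants $C$ depend only on $f$ and $r$, and $o(1)$ tends to $0$ as $n\to\infty$, uniformly in $x$. After reflecting the line if necessary, we have $I_{n-1}(x)=[x,x+\ell]$. Let $G$ and $F$ be the maps $f^{q_{n-1}}-p_{n-1}$ and $f^{q_n}-p_n$ written in the coordinate $z$ of the point $x+\ell z$. They commute, $G(0)=1$, and
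$$F=\Id-X,\qquad X>0,\qquad X(0)=m_n(x)/m_{n-1}(x).$$
By Theorem \ref{classical}(1), $F'$ and $G'$ are $1+o(1)$ on $\R$. Let $\|\cdot\|$ be the $C^2$ norm on $[-3,3]$.

\vskip.1cm
{\em Step 1: comparison with an analytic map.}
Put $x_j=f^j(x)$, $\ell_j=\ell\,(f^j)'(x)$, and
$$
 \phi_j(z)=\frac{f(x_j+\ell_jz)-x_{j+1}}{\ell_{j+1}},\qquad
 b_j=\frac{\phi_j''(0)}2,\qquad \Phi_j=\phi_{j-1}\circ\dots\circ\phi_0 .
$$
Then $\phi_j(0)=0$, $\phi_j'(0)=1$, and $F=F(0)+F'(0)\Phi_q$. The interval $[x-3\ell,x+3\ell]$ is covered by eight intervals of the form $I_{n-1}(y)$. So its first $q$ iterates have total length at most $8$, and each has length at most $8M$. The maps $f^j$, $j\le q$, thus have bounded distortion on it, and
$$
 \ell_j\le CM,\qquad {\sum}_{j<q}\ell_j\le C,\qquad \|\Phi_j\|\le C .
$$

If $r\le3$, let $\tilde\phi_j(z)=z/(1-b_jz)$. If $r>3$, let $\tilde\phi_j$ be the Taylor polynomial of $\phi_j$ at $0$ of degree $\lceil r\rceil-1$. In both cases, on any fixed bounded interval,
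$$
 \|\phi_j-\tilde\phi_j\|_{C^2}\le C\ell_j\eta,\qquad
 \|\tilde\phi_j-\Id\|_{C^3}\le C\ell_j .
$$
Let $\tilde\Phi_j=\tilde\phi_{j-1}\circ\dots\circ\tilde\phi_0$ and $e_j=\|\Phi_j-\tilde\Phi_j\|$. As long as $e_j\le1$, these bounds give $e_{j+1}\le(1+C\ell_j)e_j+C\ell_j\eta$. Hence $e_j\le C\eta$ for all $j\le q$.

\vskip.1cm
{\em Step 2: there is a polynomial $P$, of degree bounded in terms of $r$, with}
\begin{equation}\label{poly}
 \|X-P\|\le C\eta+o(1)\|P\| .
\end{equation}
Suppose that $r\le3$. Then $\tilde\Phi_q(z)=z/(1-bz)$, and $|b|<1/3$ since there is no pole in $[-3,3]$. As $\tilde\Phi_q'(1)=F'(1)/F'(0)+O(\eta)=1+o(1)$, we have $b=o(1)$. The function $z-F(0)-F'(0)\tilde\Phi_q(z)$ has the form $P(z)/(1-bz)$ with $\deg P\le2$, and \eqref{poly} follows.

Suppose that $r>3$, and let $\rho=M^{-1/3}$. For complex $z$ with $0<|z|\le2\rho$ we have $\tilde\phi_j(z)=z(1+b_jz+O(\ell_j^2|z|^2))$, and so
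$$1/\tilde\phi_j(z)=1/z-b_j+O(\ell_j^2\rho).$$
By Theorem \ref{classical}(2), $|\sum_{i<j}b_i|=|\Phi_j''(0)|/2\le CM^{1/2}$. Also $\sum\ell_i^2\le CM$. Induction on $j\le q$ now shows that for $0<|z|\le\rho$,
$$
 |1/\tilde\Phi_j(z)-1/z|\le CM^{1/2}+CM\rho\le1/(2\rho),\quad\text{and hence}\quad
 |\tilde\Phi_j(z)|\le2\rho .
$$
By Cauchy's estimates, $\tilde\Phi_q$ differs from its Taylor polynomial of degree $d=\lceil3(r-2)\rceil$ by at most $C\rho^{-d}\le C\eta$ in the norm $\|\cdot\|$. This proves \eqref{poly}.

\vskip.1cm
{\em Step 3: $X$ is nearly constant.}
Commutation gives
$$X(G(z))=G(z)-G(F(z))=(1+o(1))X(z).$$
On $[0,1]$ we have $G(z)=z+1+o(1)$, so \eqref{poly} yields $|P(z+1)-P(z)|\le C\eta+o(1)\|P\|$ there. On polynomials of bounded degree, $\max_{[0,1]}|P(z+1)-P(z)|$ and $\|P-P(0)\|$ are seminorms with the same kernel, and so they are equivalent. Therefore $\|P-P(0)\|\le C\eta+o(1)|P(0)|$, and by \eqref{poly},
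$$\|X-X(0)\|\le C\eta+o(1)X(0).$$
Consider the map of $[0,1)$ equal to $F$ where $F\ge0$, and to $G\circ F$ elsewhere. It is conjugate to the rotation by $-\theta$, and its orbits use the second branch with frequency $\theta$. Each application of $G$ moves the point by $1+o(1)$, and the orbits are bounded. Hence the average of $X$ along an orbit is $(1+o(1))\theta$. We conclude that
\begin{equation}\label{X}
 \|X-\theta\|\le C\eta+o(1)\theta .
\end{equation}

\vskip.1cm
{\em Step 4: the depth of a bottleneck.}
If $C\eta\le\e\theta/4$ in \eqref{X}, then $|\log(X(0)/\theta)|\le\e$ for large $n$. Otherwise $\|X\|\le H$, where $H$ is $\eta$ times a constant depending on $\e$. In particular $X(0)/\theta\le H/\theta$. Let $z_0=\sqrt{X(0)/H}\le1$. Since $X>0$, for $0\le z\le z_0$ we have
$$X(z)\le X(z)+X(-z)\le2X(0)+Hz^2\le3X(0).$$
So the $F$-orbit of $z_0$ makes at least $z_0/(3X(0))-1$ steps within $[0,1]$. Each step covers the fraction $\theta$ of the $\mu$-measure of this interval. Hence $z_0/(3X(0))\le1+1/\theta\le2/\theta$, that is, $X(0)/\theta\ge\theta/(36H)$. Thus $|\log(X(0)/\theta)|\le\log(36H/\theta)$.
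\end{proof}

\begin{lemma}\label{distortion}
Let $2<r<\infty$ and $0<\e<1/3$. For large $k$, the sequences \eqref{L} satisfy $\delta_n\le D_n+3\e L_n+O(1)$ as $n\to\infty$.
\end{lemma}

\begin{proof}
For $n\ge k$ put
$$\Gamma_n=Q_n-\log(M_{k-1}/\alpha_{k-1})-{\sum}_{i=k}^{n-1}s_i .$$
By Proposition \ref{key}, $M_{n-1}\le e^{-\Gamma_n}$ and $\delta_n\le Q_n-\Gamma_n+O(1)$. As $1/\theta_n\le2e^{\nu_n}$, for every $n\ge k$ at least one of the following holds:
$$
 \text{(i)}\ \ \Gamma_{n+1}=\Gamma_n+\nu_n-\e,\qquad
 \text{(ii)}\ \ \Gamma_{n+1}\ge(r-1)\Gamma_n-\log(2C_\e).
$$
Define $c$ by $(r-2)c=\log(2C_\e)+1$. Since $\Gamma_k\ge-\log(2M_{k-1})$, we have $\Gamma_k\ge c+2$ for large $k$. It suffices to prove by induction that $\Gamma_n\ge(1-3\e)L_n+c$.

Let $m\le n$ be the largest index such that either $m=k$ or (ii) holds for $m-1$. Then $\Gamma_m\ge(1-3\e)L_m+c+1$. This is clear for $m=k$. Otherwise it follows from (ii), the induction hypothesis, and $L_m\le(r-1)L_{m-1}$. From $m$ to $n$ alternative (i) applies, so by \eqref{growth},
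$$\Gamma_n\ge\Gamma_m+(1-3\e)(Q_n-Q_m)-\e .$$
Since $L_n\le L_m+Q_n-Q_m$, the claim follows.
\end{proof}

We have $L_n\le Q_n$ and $L_{n+1}\le(r-1)Q_n$. As $\e$ is arbitrary, the lemma gives
$$
 \limsup_{n\to\infty}\Bigl(1+\frac{\delta_{n+1}}{Q_n}\Bigr)\le\frac1{\beta_r(\tau)},\qquad
 \liminf_{n\to\infty}\Bigl(1+\frac{\delta_n}{Q_n}\Bigr)\le\frac1{\gamma_r(\tau)} .
$$
By the first line of \eqref{intervals}, if $\beta<\beta_r(\tau)$ then $\mu(J)\le|J|^\beta$ for all sufficiently short $J$. This is the H\"older property of $h$, and it implies $\ld(x)\ge\beta_r(\tau)$. The second line, applied to the balls centered at $x$ of measure $\alpha_{n-1}$, gives $\ud(x)\ge\gamma_r(\tau)$. The case $r=\infty$ follows by passing to the limit in $r$. \qed

\subsection{Proof of Theorem \ref{main}(2) and (3)}
We first describe one step of the construction. Then we iterate it along a sequence of parameters, and finally we choose this sequence.

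\begin{definition}
An analytic circle diffeomorphism $g$ has {\em frequency at most $N$} if $g''/g'$ extends holomorphically to $\{|\Im z|<1/N\}$ and is bounded there by $N$. For $2<r<\infty$ we put
$$Z_r(g)=\Bigl(\int_0^1g'(x)^{r-1}dx\Bigr)^{1/(r-2)}.$$
\end{definition}

The number $Z_r(g)$ is a power mean of $g'$ with respect to the probability measure $g'dx$. So it is nondecreasing in $r$.

For $K\ge1$ and an integer $q\ge1$, let $A=A_{K,q}$ be the analytic circle diffeomorphism with $A(0)=0$ and $\tan\pi qA(x)=K\tan\pi qx$. It commutes with $R_{1/q}$, satisfies $|A-\Id|\le1/(2q)$, and
\begin{equation}\label{A}
\begin{aligned}
 A'(x)&=\frac{K}{\cos^2\pi qx+K^2\sin^2\pi qx}\;\ge\;\frac1K,\\
 A'(A^{-1}(y))&=K\cos^2\pi qy+K^{-1}\sin^2\pi qy .
\end{aligned}
\end{equation}
Write $A'=K/(1+u^2)$ with $u=\sqrt{K^2-1}\,\sin\pi qz$. On $\{|\Im z|<1/(10Kq)\}$ we have $|\Im u|<1/3$ and $|u'|\le10Kq/3$. Hence $|A'|\le2K$ and $|2u/(1+u^2)|\le3$ there, and $A$ has frequency at most $10Kq$. Also,
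\begin{equation}\label{peak}
 A'\ge K/11\quad\text{on the intervals }\ [\,i/q,\ i/q+1/(Kq)\,],\quad i\in\Z .
\end{equation}

\begin{lemma}\label{step}
For each $2<r<\infty$ there is a constant $C(r)$ with the following property. Let $g$ have frequency at most $q_n/C(r)$, and let $K\ge1$ be such that $\eta=Kq_n/q_{n+1}\le1/C(r)$. Then there is an analytic circle diffeomorphism $\Psi$ such that the maps
$$
 \tilde g=g\circ\Psi\circ A_{K,q_n},\qquad f=g\circ R_\tau\circ g^{-1},\qquad
 \tilde f=\tilde g\circ R_\tau\circ\tilde g^{-1}
$$
satisfy the following.
\begin{enumerate}
\item $|\Psi-\Id|\le1/(2q_n)$ and $1/2\le\Psi'\le2$.
\item $\tilde g$ has frequency at most $C(r)Kq_n$.
\item $Z_r(\tilde g)\ge KZ_r(g)/C(r)$.
\item $\|\tilde f\circ f^{-1}-\Id\|_{C^r}\le C(r)\,\eta\,\bigl(q_n/Z_r(g)\bigr)^{r-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $p/q=p_n/q_n$, $A=A_{K,q}$, $Z=Z_r(g)$, and $\Sigma_s=\{|\Im z|<s/q\}$. Constants $C$ depend only on $r$. We may assume that $\eta$ is small in terms of $r$ and that $g$ has frequency at most $q/(100r)$. Then
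\begin{equation}\label{slow}
 |\log g'(z)-\log g'(z')|\le q|z-z'|/(100r)\quad\text{on }\Sigma_8 .
\end{equation}

Let $T=A\circ R_\tau\circ A^{-1}$ and $v=T-R_\tau$. The map $T$ is the composition of $R_{p/q}$ with the time $\tau-p/q$ map of the $1/q$-periodic vector field $A'\circ A^{-1}$. By \eqref{A} this field is bounded by $CK$ on $\Sigma_8$, and $K|\tau-p/q|\le\eta/q^2$. So for $|j|\le q$ the map $T^j$ is holomorphic on $\Sigma_7$, and there
\begin{equation}\label{T}
 |T^j(z)-z-j\tau|\le C|j|\eta/q^2\le1/q,\qquad |v|\le C\eta/q^2 .
\end{equation}

We now redistribute $v$ along the orbits of $T$ according to a weight $W$. Put
$$
 W(z)=g'(z+\tau)^{r-1},\qquad U=\sum_{j=0}^{q-1}W\circ T^j,\qquad w_j=\frac{W\circ T^j}{U}.
$$
Let $z\in\Sigma_7$ and $x=\Re z$. The arcs $[x+jp/q,\,x+jp/q+1/q]$, $0\le j<q$, tile the circle. Every point $t$ of the $j$-th arc is within $10/q$ of $T^j(z)$, so $|\log W(T^j(z))-\log W(t)|\le1/10$ by \eqref{slow}. Averaging over each arc and summing, we obtain on $\Sigma_7$
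\begin{equation}\label{U}
 \Re U\ge qZ^{r-2}/2,\qquad \sum_j|W\circ T^j|\le2qZ^{r-2},\qquad \sum_j|w_j|\le4 .
\end{equation}
On $\Sigma_6$ define
$$
 \zeta=\sum_{j=0}^{q-1}(w_jv)\circ T^{-j}=W\sum_{j=0}^{q-1}\frac vU\circ T^{-j},\qquad
 \psi=-\sum_{1\le i\le j<q}(w_jv)\circ T^{-i}.
$$
These functions are $1$-periodic and real on $\R$. Since $\sum w_j=1$, telescoping gives $\psi\circ T-\psi=\zeta-v$. So $\Psi=\Id+\psi$ satisfies the exact identity
\begin{equation}\label{exact}
 \Psi\circ T=\Psi+\tau+\zeta .
\end{equation}
By \eqref{T} and \eqref{U},
$$
 |\psi|\le C\eta/q,\qquad |\zeta|\le C\eta\,q^{-2}Z^{2-r}|W|\le C\eta/q .
$$
Hence $|\psi'|\le C\eta$ and $|\psi''|\le C\eta q$ on $\Sigma_5$. This proves (1). It also shows that $\Psi^{-1}$ is holomorphic on $\Sigma_4$ and moves points by at most $1/(2q)$.

On $\{|\Im z|<1/(10Kq)\}$ we have $|A'|\le2K$, so $A$ maps this strip into $\Sigma_1$. The chain rule now gives $|\tilde g''/\tilde g'|\le CKq$ on the strip, which is (2). By (1) and \eqref{slow}, $\tilde g'(x)\ge g'(t)A'(x)/C$ for real $x,t$ with $|x-t|\le1/q$. Together with \eqref{peak} this gives $\int(\tilde g')^{r-1}\ge C^{-1}K^{r-2}\int(g')^{r-1}$, which is (3).

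It remains to prove (4). By \eqref{exact}, $\Psi\circ T\circ\Psi^{-1}=(\Id+\xi)\circ R_\tau$, where $\xi(z)=\zeta(\Psi^{-1}(z-\tau))$. Therefore
$$\chi\overset{\rm def}{=}\tilde f\circ f^{-1}-\Id=g\circ(\Id+\xi)\circ g^{-1}-\Id .$$
Fix $x\in\R$, and let $y=g(x)$ and $\ell(y)=g'(x)/q$. By \eqref{slow}, $\ell(y)\le2$. On the disc $|z-x|<4/q$ we have
$$|\xi|\le1/q\qquad\text{and}\qquad|\xi|\le C\eta\,q^{-2}Z^{2-r}g'(x)^{r-1}.$$
Also $|g'(z)/g'(x)-1|\le1/10$ for $|z-x|<5/q$. So $g^{-1}$ is holomorphic on the disc of radius $2\ell(y)$ about $y$ and maps it into $\{|z-x|<4/q\}$. On that disc,
$$|\chi|\le CE\,\ell(y)^r,\qquad\text{where }E=\eta\,(q/Z)^{r-2}.$$
By Cauchy's estimates, $|\chi^{(s)}|\le CE\,\ell(y)^{r-s}$ within distance $\ell(y)$ of $y$, for all integers $0\le s\le r+1$. This bounds the derivatives of order up to $\lfloor r\rfloor$ by $CE$. For non-integer $r$ we must also bound the H\"older quotient of $\chi^{(\lfloor r\rfloor)}$ at points $y,y'$, say with $\ell(y)\ge\ell(y')$. If $|y-y'|\le\ell(y)$, we use the estimate with $s=\lfloor r\rfloor+1$. Otherwise we use it with $s=\lfloor r\rfloor$ at both points. In each case the quotient is at most $CE$.
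\end{proof}

The lemma remains true if $C(r)$ is enlarged. So we may assume that $C(r)\ge10$, that $C(3)\le C(4)\le\dots$, and, by \eqref{peak}, that $Z_r(A_{K,1})\ge K/C(r)$.

For finite $r$ let $r_n=r$ for all $n$. For $r=\infty$ let $(r_n)$ be a nondecreasing sequence of integers $r_n\ge3$ tending to infinity, with $C(r_n)\le n$ for large $n$. It will be specified later. We use a version of \eqref{L} with a little room to spare.

\begin{definition}
A sequence $(\Lambda_n)_{n\ge k}$ is {\em admissible} if $1\le\Lambda_k\le Q_k$ and
$$
 \min\bigl\{\Lambda_n+\nu_n,\ (r_n-1)(\Lambda_n+\sqrt{\Lambda_n}\,)\bigr\}
 \;\le\;\Lambda_{n+1}\;\le\;\Lambda_n+\nu_n
$$
for all $n\ge k$. It is {\em extremal} if the left inequality is always an equality. We put $\Delta_n=Q_n-\Lambda_n$ and
$$
 u(\Lambda)=\limsup_{n\to\infty}\Delta_{n+1}/Q_n,\qquad
 l(\Lambda)=\liminf_{n\to\infty}\Delta_n/Q_n .
$$
\end{definition}

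The sequence $\Delta_n$ is nonnegative and nondecreasing. Since $\Lambda_{n+1}-\Lambda_n\ge\min\{\nu_n,1\}$, the sequence $\Lambda_n$ grows at least linearly, by \eqref{growth}.

\begin{proposition}\label{realize}
For every admissible $\Lambda$ there is $f\in\F^r_\tau$ with
$$\dim_H\mu=\frac1{1+u(\Lambda)}\qquad\text{and}\qquad\dim_P\mu=\frac1{1+l(\Lambda)} .$$
\end{proposition}

\begin{proof}
If $\Delta_n$ is eventually constant, take $f=R_\tau$. Otherwise let $n_1<n_2<\dots$ be all the indices with $\Delta_{n+1}>\Delta_n$, starting from a large one. A hat denotes the value at $n_j$. Thus $\hat q_j=q_{n_j}$, $\hat\Lambda_j=\Lambda_{n_j}$, and so on. Put
$$C_j=C(\hat r_j),\qquad K_j=e^{\hat\Delta_{j+1}-\hat\Delta_j}.$$
Note that $\hat\Delta_{j+1}=\Delta_{n_j+1}$ and $\Lambda_{n_j+1}\ge(\hat r_j-1)(\hat\Lambda_j+\hat\Lambda_j^{1/2})$. Hence
\begin{equation}\label{eta}
 K_j\hat q_j/q_{n_j+1}=e^{\hat\Lambda_j-\Lambda_{n_j+1}}
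 \le\exp\bigl(-(\hat r_j-2)\hat\Lambda_j-(\hat r_j-1)\hat\Lambda_j^{1/2}\bigr).
\end{equation}
The ratios $\hat\Lambda_{j+1}/\hat\Lambda_j$ are at least $\min_nr_n-1>1$. So both $j$ and $\log C_j\le\log n_j$ are $O(\log\hat\Lambda_j)$, uniformly in the choice of a large $n_1$. We can therefore fix $n_1$ so that for all $j\ge1$,
\begin{equation}\label{room}
 C_j^{2j}\le\exp\hat\Lambda_j^{1/2},\qquad
 K_j\hat q_j/\hat q_{j+1}=e^{\hat\Lambda_j-\hat\Lambda_{j+1}}\le\exp(-\hat\Lambda_{j+1}^{1/2}).
\end{equation}

\vskip.1cm
{\em Construction.}
Let $g_1=A_{K,1}$ with $K=e^{\hat\Delta_1}=\hat q_1e^{-\hat\Lambda_1}$. We construct maps $g_j$ of frequency at most $\hat q_j/C_j$ such that
$$Z_{\hat r_j}(g_j)\ge e^{\hat\Delta_j}C_j^{-j}.$$
Both properties hold for $j=1$. Given $g_j$, we apply Lemma \ref{step} with $\hat r_j$, $n_j$, and $K_j$, as we may by \eqref{eta} and \eqref{room}. We obtain
$$g_{j+1}=g_j\circ\Psi_j\circ A_j,\qquad A_j=A_{K_j,\hat q_j}.$$
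The two properties for $g_{j+1}$ follow from parts (2) and (3) of the lemma, \eqref{room}, and the monotonicity of $Z_r$ in $r$.

Let $h_j=g_j^{-1}$ and $f_j=g_j\circ R_\tau\circ h_j$. By part (4), \eqref{eta}, and \eqref{room}, we have $f_{j+1}=(\Id+\chi_j)\circ f_j$ with
$$
 \|\chi_j\|_{C^{\hat r_j}}\le C_j\,\frac{K_j\hat q_j}{q_{n_j+1}}\,
 \bigl(e^{\hat\Lambda_j}C_j^{\,j}\bigr)^{\hat r_j-2}
 \le C_j\exp(-\hat\Lambda_j^{1/2})\le\exp(-\hat\Lambda_j^{1/2}/2).
$$
Thus $\sum\|\chi_j\|_{C^s}<\infty$, where $s=r$ if $r$ is finite, and $s$ is any positive integer if $r=\infty$. For a fixed large $i$ consider the maps $(\Id+\chi_j)\circ\dots\circ(\Id+\chi_i)$, $j\ge i$. As long as they stay within $1/2$ of $\Id$ in $C^s$, the factor $\Id+\chi_j$ changes the composition by $O(\|\chi_j\|_{C^s})$. So they do stay there, and they converge in $C^s$. Hence $f_j$ converges to a $C^r$ diffeomorphism $f$.

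We have $|h_{j+1}-h_j|\le1/\hat q_j$. So $h_j$ converges uniformly to a monotone map $h$ with
\begin{equation}\label{h}
 |h-h_j|\le2/\hat q_j,\qquad h\circ f=R_\tau\circ h .
\end{equation}
Thus $f\in\F^r_\tau$, and $\mu(J)=|h(J)|$ for every interval $J$.

\vskip.1cm
{\em Dimensions.}
By the Borel--Cantelli lemma, $\mu$-almost every $x$ satisfies $\dist(\hat q_jh(x),\Z)\ge j^{-2}$ for all large $j$. Fix such an $x$. By \eqref{A}, for large $j$,
\begin{equation}\label{typical}
 1/K_j\le A_j'(y)\le j^4/K_j\qquad\text{if }\ |y-h(x)|\le2j^{-3}/\hat q_j .
\end{equation}
By \eqref{room}, $8/\hat q_{j+1}\le j^{-3}/\hat q_j$ for large $j$. So \eqref{typical} applies to $y=h_{j+1}(x)$, and the chain rule gives
$$\log g_j'(h_j(x))=-\hat\Delta_j+O(j\log j)=-\hat\Delta_j+o(\hat Q_j).$$

Let $J$ be a ball centered at $x$, write $\mu(J)=e^{-t}$, and suppose that $8/\hat q_{j+1}\le\mu(J)\le8/\hat q_j$. By \eqref{h}, the length of $h_{j+1}(J)$ is between $\mu(J)/2$ and $2\mu(J)$, and the length of $h_j(J)$ is at most $12/\hat q_j$. The frequency bound shows that $g_j$ has bounded distortion on $h_j(J)$. Hence $|J|$ is comparable to
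$$g_j'(h_j(x))\int_{h_{j+1}(J)}A_j'(y)\,dy .$$
Since $A_j'\ge1/K_j$, it follows that
\begin{equation}\label{profile}
 \frac{\log\mu(J)}{\log|J|}\ge\frac t{t+\hat\Delta_{j+1}}+o(1).
\end{equation}
By \eqref{typical}, equality holds here if $\mu(J)\le j^{-3}/\hat q_j$. In that range $t$ runs from $(1+o(1))\hat Q_j$ to $(1+o(1))\hat Q_{j+1}$. In the remaining range $t=(1+o(1))\hat Q_j$, and $J$ is contained in the ball of measure $8/\hat q_j$. The equality case for $j-1$ applies to that ball, so the left side of \eqref{profile} is at most $\hat Q_j/(\hat Q_j+\hat\Delta_j)+o(1)$. Therefore
$$
 \ld(x)=\liminf_{j\to\infty}\frac{\hat Q_j}{\hat Q_j+\hat\Delta_{j+1}},\qquad
 \ud(x)=\limsup_{j\to\infty}\frac{\hat Q_j}{\hat Q_j+\hat\Delta_j}.
$$
These are the required values, because $\Delta_n=\hat\Delta_{j+1}$ for $n_j<n\le n_{j+1}$.
\end{proof}

It remains to choose $\Lambda$. We call $n$ an {\em additive step} of \eqref{L} if $L_{n+1}=L_n+\nu_n$, and a {\em multiplicative step} otherwise.

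\vskip.2cm
\noindent{\bf The endpoints.}
For $2<s<\infty$ let $\Lambda^s$ be the extremal sequence with $r_n\equiv s$ and $\Lambda^s_3=1$. Let $L$ be the sequence \eqref{L} with a parameter $s'>s$ and any $k$. There is $\kappa<1$ such that $\Lambda^s_{n+1}\le\kappa(s'-1)\Lambda^s_n$ for large $n$. So at every late multiplicative step the ratio $\Lambda^s_n/L_n$ is multiplied by at most $\kappa$. At an additive step neither $\Lambda^s_n-L_n$ nor $\max\{1,\Lambda^s_n/L_n\}$ increases. Whether there are finitely or infinitely many multiplicative steps, it follows that $\Lambda^s_n\le L_n+O(1)$. Hence
\begin{equation}\label{ends}
 \frac1{1+u(\Lambda^s)}\le\beta_{s'}(\tau),\qquad
 \frac1{1+l(\Lambda^s)}\le\gamma_{s'}(\tau)\qquad\text{for all }s'>s .
\end{equation}
Together with Proposition \ref{realize} and part (1), this proves (3) for every finite $r$ at which the monotone functions $s\mapsto\beta_s(\tau)$ and $s\mapsto\gamma_s(\tau)$ are continuous.

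Now let $r=\infty$, and write $\Delta^s_n=Q_n-\Lambda^s_n$. By \eqref{ends} we can choose integers $N_4<N_5<\dots$ with $N_s\ge C(s)$ so that
$$
\begin{aligned}
 Q_n/(Q_n+\Delta^s_n)&\le\gamma_\infty(\tau)+1/s&&\text{for all }n\ge N_s,\\
 Q_n/(Q_n+\Delta^s_{n+1})&\le\beta_\infty(\tau)+1/s&&\text{for some }n\in[N_s,N_{s+1}).
\end{aligned}
$$
Put $r_n=s$ for $N_s\le n<N_{s+1}$, and $r_n=3$ for $n<N_4$. Let $\Lambda$ be the extremal sequence with $\Lambda_3=1$. By monotonicity of the recursion, $\Lambda_n\le\Lambda_n^s$ for $n\le N_{s+1}$. So $1/(1+u(\Lambda))\le\beta_\infty(\tau)$ and $1/(1+l(\Lambda))\le\gamma_\infty(\tau)$. This completes the proof of (3).

\vskip.2cm
\noindent{\bf The intermediate values.}
First we show that, for every finite $r$, extremal sequences give dimensions arbitrarily close to $\beta_r(\tau)$ and to $\gamma_r(\tau)$. Fix $k$ in \eqref{L} and $\e>0$. Start an extremal sequence at a large index $m$ with $\Lambda_m=L_m$. The ratio $\Lambda_n/L_n\ge1$ does not increase at additive steps. At a multiplicative step it is multiplied by at most $1+L_n^{-1/2}$, while $L_n$ is multiplied by $r-1$. So if $m$ is large, then $\Lambda_n\le(1+\e)L_n$ for all $n\ge m$. This gives $\Delta_n\ge D_n-\e Q_n$ and $\Delta_{n+1}\ge D_{n+1}-\e(r-1)Q_n$, as required.

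The value $1$ is realized by $R_\tau$. By Proposition \ref{realize}, part (2) thus reduces to the following claim. If $c>0$ and some extremal sequence has $l>c$, then some admissible sequence has $l=c$; and likewise for $u$.

We use a continuity property. The map taking $\Lambda_n$ to $\Lambda_{n+1}$ in an extremal sequence is increasing, and its ratio to $\Lambda_n$ is decreasing. So for two extremal sequences the inequalities $\Lambda_m\le\Lambda'_m\le(1+\e)\Lambda_m$ persist for all $n\ge m$, and they imply
\begin{equation}\label{cont}
 |\Delta_n-\Delta_n'|\le\e Q_n,\qquad |\Delta_{n+1}-\Delta'_{n+1}|\le2\e r_nQ_n .
\end{equation}

Consider $l$. Discarding initial terms, we may assume that the given sequence satisfies $\Delta_n\ge cQ_n$ for all $n$. Let $\Lambda$ be any admissible sequence with this property which is extremal from an index $m$ on. For $N\ge m$ modify it by keeping $\Delta_n$ constant for $m\le n\le N$ and continuing extremally from $N$. The modifications for $N$ and $N+1$ are joined by a path of admissible sequences, obtained by varying $\Lambda_{N+1}$ and continuing extremally. By \eqref{cont}, $\inf_{n>m}\Delta_n/Q_n$ is continuous along these paths. It is at least $c$ for $N=m$, and less than $c$ for large $N$. So it equals $c$ for some sequence on one of the paths. For this sequence choose $n>m$ with $\Delta_n/Q_n\le c+1/m$, and repeat the argument with a new, sufficiently large $m>n$. In the limit we obtain an admissible sequence with $l=c$.

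Consider $u$, with $r$ finite. Suppose that some extremal sequence has $u\le c$. We interpolate between its value and that of the given sequence at a common index, and continue extremally. By \eqref{cont}, one of the resulting sequences has $u=c$. Suppose instead that all extremal sequences have $u>c$. Define an admissible sequence by taking $\Delta_3=0$ and letting $\Delta_{n+1}$ be the smaller of $cQ_n$ and the largest admissible value. It has $u\le c$, so none of its tails is extremal. Hence $\Delta_{n+1}=cQ_n$ infinitely often, and $u=c$.

For $r=\infty$ the claim about $u$ is not needed. Indeed, if $\beta_\infty(\tau)<1$, then $\tau$ is Liouville by the first paragraph of Section \ref{cors}, and all Hausdorff dimensions are realized by \cite[Theorem 1.5]{S}. \qed

\subsection{Proofs of Corollaries \ref{corH} and \ref{corP}}\label{cors}
Suppose that $r>\omega$. The ratio $L_n/Q_n\le1$ does not decrease at additive steps. At late multiplicative steps it is multiplied by at least a fixed number greater than $1$. So there are finitely many multiplicative steps, $D_n$ is bounded, and $\beta_r(\tau)=1$.

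The two bounds in Corollary \ref{corH} follow from
$$Q_{n+1}-(r-1)Q_n\le D_{n+1}\le Q_{n+1}.$$
If $Q_{n+1}/Q_n\to\omega-1>r-1$, then $L_n\le(r-1)^n=o(Q_n)$. This gives $\beta_r(\tau)=1/\omega$ and $\gamma_r(\tau)=1/2$.

Since $L_n\to\infty$, every late step with $q_{n+1}\le2q_n$ is additive. Let the partial quotients of $\tau$ equal $1$, except that the one with index $n_i+1$ is $\lceil q_{n_i}^{\omega-2}\rceil$, where $Q_{n_i}=o(Q_{n_{i+1}})$. Then $\tau$ has exponent $\omega$, and for large $n$ the sequence $D_n$ changes only at the steps $n_i$. Hence $D_{n_i}=o(Q_{n_i})$ and $D_{n_i+1}=(\omega-r+o(1))Q_{n_i}$. So $\beta_r(\tau)=1/(1+\omega-r)$, and Corollary \ref{corH} is proved.

The first statement of Corollary \ref{corP} follows from Theorem \ref{main} and $D_n\le Q_n$. For $\tau=\sum10^{-i!}$ the late partial sums are convergents, with denominators $q_{n_i}=10^{i!}$. We have $Q_{n_i+1}=iQ_{n_i}+O(1)$ and $Q_{n_{i+1}}=(i+1)Q_{n_i}$. So for $n_i<n\le n_{i+1}$,
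$$L_n\le(r-1)Q_{n_i}+Q_n-Q_{n_i+1}\le rQ_{n_i}+O(1)=o(Q_n).$$
Thus $\gamma_r(\tau)=1/2$ for all $r$.

Finally, for a residual set of $\tau$ and every $i$ there are $n>m>i$ such that $Q_n>iQ_m$ and the partial quotients with indices $m+1,\dots,n$ equal $1$. For large $i$ we then have $D_n=D_m<Q_n/i$. Hence $\gamma_r(\tau)=1$ for all $r$. \qed

\subsection{Proof of Theorem \ref{low}}
\ \vskip.1cm
\noindent{\bf The case of $r=2$.}
Let $\e\in(0,1)$. Since $\eta_n\to0$, Proposition \ref{key} gives
$$\delta_n\le\e n+{\sum}_{1\le i<n}\log^+(\e/\theta_i)+O(1).$$
The sum is at most $Q_n+O(1)$, and $n=O(Q_n)$. So $\delta_n\le(1+o(1))Q_n$, and \eqref{intervals} yields $\ld\ge1/\omega$ and $\ud\ge1/2$. The integral of $\log^+(\e/t)$ against the Gauss measure is at most $2\e$. By the ergodic theorem, applied for rational $\e$, for almost every $\tau$ we have $\delta_n=o(n)$ for all $f\in\F^2_\tau$. Then \eqref{intervals} gives $\ld\ge1$ everywhere.

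\vskip.2cm
\noindent{\bf The case of $r<2$.}
Let $V$ be a $C^\infty$ vector field with support in $(0,1)$ such that $V'\ge-1$ and $V(x)=1/2-x$ on $[1/4,3/4]$. Let $\varphi^t$ be its flow. Given $b\in(0,1]$ and a large $n$, put $q=q_n$, $w=\alpha_{n-1}$, and
$$
 t=(1/b-1)\log(1/w),\qquad t_i=t\,\min\{1,\ 4i/q,\ 4(q-1-i)/q\}.
$$
The arcs $J_i=[i\tau,i\tau+w]$, $0\le i<q$, do not overlap and have total length at least $1/2$. Let $A$ act on $J_i$ as an affine copy of $\varphi^{t_i}$, and as the identity elsewhere. Then
$$|A-\Id|\le w\qquad\text{and}\qquad(A^{-1})'\le w^{1-1/b}.$$
Since $t_0=t_{q-1}=0$, the map $A\circ R_\tau\circ A^{-1}\circ R_{-\tau}$ is a copy of $\varphi^{t_i-t_{i-1}}$ on $J_i$ for $1\le i<q$, and is the identity elsewhere. As $|t_i-t_{i-1}|\le8tw$, this map and its inverse are within $Ctw^{2-r}$ of $\Id$ in $C^r$, for $1\le r<2$. This bound tends to $0$ as $n\to\infty$.

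Let $h_1=\Id$, $h_{j+1}=A_j^{-1}\circ h_j$, and $f_j=h_j^{-1}\circ R_\tau\circ h_j$. Here $A_j$ is the map above with $b=b_j=\max\{\beta,1/j\}$ and $w=w_j$. We choose $w_j\le w_{j-1}/100$ so small that
\begin{itemize}
\item the derivatives of $h_j^{\pm1}$ are at most $\log(1/w_j)$;
\item $f_{j+1}^{\pm1}$ is within $2^{-j}$ of $f_j^{\pm1}$ in $C^{2-1/j}$;
\item $|h_{j+1}^{-1}-h_j^{-1}|\le2^{-j}$.
\end{itemize}
Then $h_j$ converges to a homeomorphism $h$ with $|h-h_j|\le2w_j$. The maps $f_j$ converge to the minimal diffeomorphism $f=h^{-1}\circ R_\tau\circ h$, which is $C^r$ for all $r<2$.

Suppose that $\beta>0$, that $j$ is large, and that $8w_{j+1}\le\mu(J)<8w_j$. Then
$$\mu(J)/2\le|h_{j+1}(J)|\le w_j^{1-1/\beta}\log(1/w_j)\,|J| .$$
Replacing $w_j$ by the smaller number $\mu(J)/8$ increases the right side. Hence $\ld\ge\beta$ everywhere.

Let $E_j$ be the union of the middle quarters of those arcs $J_i$ of step $j$ for which $t_i=t$. Its length is at least $1/20$ for large $j$. If $h(x)\in E_j$, then $h_{j+1}(x)$ lies in the middle half $J'$ of such an arc. The interval $h_{j+1}^{-1}(J')$ contains $x$, has measure at least $w_j/4$, and has length at most $w_j^{1/b_j}\log(1/w_j)$. So $\ld(x)\le\beta$ whenever $h(x)\in E_j$ for infinitely many $j$. The set of such $x$ has $\mu$-measure at least $1/20$, and by ergodicity $\dim_H\mu=\beta$. \qed

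\end{document}
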